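\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{defn}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\1}{\mathbf 1}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\na}{\nabla}
\newcommand{\lec}{\lesssim}
\newcommand{\gec}{\gtrsim}
\newcommand{\D}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}

\title[The Zakharov system in three dimensions]{Scattering and well-posedness
for the Zakharov system at the critical space in three spatial dimensions
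without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We treat the Zakharov system on $\R^3$ at the critical regularity
$(k,l)=(0,-1/2)$. Small data in $L^2\times\dot H^{-1/2}\times\dot H^{-3/2}$ are
shown to give global solutions that scatter. No radial symmetry, angular
regularity or spatial weight is assumed. This extends the theorem of Kato and
Tsugawa from $d\ge4$ to $d=3$. At frequency zero a logarithmic condition on the
wave data is enough, so small data scattering also holds in the energy space up
to that logarithm. For large data we obtain local well-posedness at the same
endpoint. The main tool is a weighted $L^2$ estimate for the Schr\"odinger
equation whose weight is the modulus of a free wave.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the initial value problem for the Zakharov system
\begin{equation}\label{Z}
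\begin{cases}
i\p_tu+\Delta u=nu,\qquad \p_t^2n-\Delta n=\Delta|u|^2,
 \qquad (t,x)\in\R\times\R^d,\\
(u,n,\p_tn)(0)\in H^k(\R^d)\times\dot H^l(\R^d)\times\dot H^{l-1}(\R^d),
\end{cases}
\end{equation}
a model of Langmuir waves in a plasma. The complex function $u$ represents the
electric field and the real function $n$ the fluctuation of the ion density.
We replace $n$ by $n+i|\na|^{-1}\p_tn$ and keep the same letter for the new
unknown. The system becomes
\begin{equation}\label{Z1}
\begin{cases}
i\p_tu+\Delta u=(\re n)u,\qquad (i\p_t-|\na|)n=|\na||u|^2,\\
(u,n)(0)=(u_0,n_0)\in H^k(\R^d)\times\dot H^l(\R^d).
\end{cases}
\end{equation}
Its critical exponent in the sense of Ginibre, Tsutsumi and Velo \cite{GTV} is
$(k,l)=((d-3)/2,(d-4)/2)$. Kato and Tsugawa \cite{KTs} proved global
well-posedness and scattering for small data at this exponent when $d\ge4$. We
prove it for $d=3$, where $(k,l)=(0,-1/2)$.

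Let $H^{-1/2}_{\log}$ be the space with norm $\|\mu(|\xi|)\hat f\|_{L^2(\R^3)}$,
where
\[
\mu(r)=r^{-1/2}\quad(r\ge1),\qquad \mu(r)=(1+\log(1/r))^5\quad(0<r\le1).
\]
Then $\dot H^{-\sigma}\subset H^{-1/2}_{\log}\subset H^{-1/2}$ for every
$0<\sigma\le1/2$.

\begin{thm}\label{main}
Let $d=3$, and let $\HH$ be either $\dot H^{-1/2}$ or $H^{-1/2}_{\log}$.

\noindent(i) The system \eqref{Z1} is globally well-posed for small data in
$L^2\times\HH$, and the solutions scatter in $L^2\times\HH$.

\noindent(ii) If such data also lie in the energy space $H^1\times L^2$, with a
norm of any size, then the solution is bounded and scatters in $H^1\times L^2$.

\noindent(iii) The system \eqref{Z1} is locally well-posed for all data in
$L^2\times H^{-1/2}$.
\end{thm}

\begin{rem}
By (i) and \cite{KTs}, small data scatter in the critical space
$H^k\times\dot H^l$ for every $d\ge3$. No other dimension can be reached by
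iteration: for $d=1,2$ the critical $l$ is below $-1/2$, where the flow map is
not $C^2$ \cite{Ho,BHHT}.
\end{rem}

\begin{rem}
We do not prove small data scattering in the whole of $L^2\times H^{-1/2}$ or of
$H^1\times L^2$. Lemma \ref{low} loses a power of $\log(1/\la)$ at wave
frequency $\la\ll1$, and we add up these frequencies by the triangle
inequality. The weight $\mu$ pays for both. We do not know whether it can be
removed.
\end{rem}

Propositions \ref{wp} and \ref{scat} give the precise form of the theorem. We
now describe earlier work. For $d\ge4$, the critical result \cite{KTs} (see
also Bejenaru, Guo, Herr and Nakanishi \cite{BGHN} for $d=4$) was extended by
Candy, Herr and Nakanishi \cite{CHN} to the sharp range of $(k,l)$ and to large
wave data. Candy and Nakanishi \cite{CN} proved scattering below the ground
state for $d=4$.

For $d=3$, Bourgain and Colliander \cite{BC} proved well-posedness in the energy
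space. Bejenaru and Herr \cite{BH} and Sanwal \cite{Sa} obtained local
well-posedness arbitrarily close to $(0,-1/2)$, and left this endpoint open.
Small data scattering was shown by Guo and Nakanishi \cite{GN} for radial data
of finite energy, by Guo, Lee, Nakanishi and Wang \cite{GLNW} under angular
regularity, by Hani, Pusateri and Shatah \cite{HPS} in weighted spaces, and by
Kato and Kinoshita \cite{KK} for radial data in the critical space. Small data
scattering in any translation invariant space on $\R^3$ is listed as an open
problem in \cite{CN}; for the energy space see also \cite{GN2}. On the related
quadratic Schr\"odinger equation in $\R^3$, see Bejenaru, Borges and Chan
\cite{BBC}, who use trilinear restriction estimates.

The difficulty in three dimensions is slow decay. In \cite{KTs} the resonant
part of $\iint nu\bar v$ is estimated with $n\in L^\infty_tL^{d/2}_x$ and
$u,v\in L^2_tL^{2d/(d-2)}_x$. For $d=3$ this asks for $n(t)\in L^{3/2}$, which no
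$L^2$ based Sobolev norm controls. Our substitute is the estimate
\begin{equation}\label{key}
\iint_{\R^{1+3}}|e^{-it|\na|}P_\la\phi|\,|e^{it\Delta}P_Nf|^2\,dx\,dt
\lec N^{-1/2}\|\phi\|_{L^2}\|f\|_{L^2}^2\qquad(N\gg1,\ \la\lec N)
\end{equation}
together with its retarded version. It says that the square root of the modulus
of a free wave is a smooth perturbation in the sense of T.~Kato \cite{Ka}. We
prove it by a $TT^*$ argument. When the Schr\"odinger kernel is placed between
two free waves, the resulting quadrilinear form can be regrouped into a family
of generalized Radon transforms. This gives decay in the time separation
(Lemma \ref{decay}). As in \cite{KTs}, we then intersect a $V^2$ space with a
space that has a retarded estimate of its own. Here that space is defined by the
weights in \eqref{key}.

A second difficulty appears at bounded frequencies, where a Schr\"odinger wave
can travel at the speed of sound. There the method behind \eqref{key} loses a
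power of the wave frequency. We reduce the loss to a logarithm by combining the
almost orthogonality that the method provides with a convolution estimate that
has no loss.

Section 2 contains the weighted estimates, the function spaces and the dyadic
trilinear estimates. In Section 3 these are summed to give bilinear estimates
for the Duhamel terms. Theorem \ref{main} is proved in Section 4.

\section{Notation and preliminary lemmas}

From now on $d=3$. We write $\|\cdot\|_2$ for the norm of $L^2(\R^3)$ or
$L^2(\R^{1+3})$, and $\|\cdot\|$ for operator norms between $L^2$ spaces. The
letters $\la,M,N,R$ denote numbers in $2^\Z$. The Littlewood--Paley operator
$P_\la$ has its symbol in $\la/2\le|\xi|\le2\la$.

For a real function $h$ put $U_h(t)=e^{-ith(D)}$. The groups $S(t)=e^{it\Delta}$
and $W(t)=e^{-it|\na|}$ correspond to $h=|\xi|^2$ and $h=|\xi|$. For any $h$, we
call $U_h(t)\phi$ a \emph{free wave} of \emph{size} $\|\phi\|_2$. A
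\emph{$J$-step wave of size $\varepsilon$} is a sum $\sum_{k\le J}\1_{I_k}(t)F_k$,
where the $I_k=[t_{k-1},t_k)$ are disjoint bounded intervals and the $F_k$ are
free waves of size at most $\varepsilon$.

We use the spaces of Koch and Tataru \cite{KoT}. The atoms of $U^p_h$ are the
step waves with $\sum_k\|F_k(0)\|_2^p\le1$. The space $V^2_h$ consists of the
right-continuous $f$ that vanish at $-\infty$ and for which $U_h(-t)f(t)$ has
finite $2$-variation in $L^2$. The operators $Q_M$, $Q_{\le M}$ and
$Q_{>M}=1-Q_{\le M}$ are Littlewood--Paley operators in time applied to
$U_h(-t)f(t)$. Functions on $[0,T)$, $T<\infty$, are extended by zero. No
implicit constant depends on $T$.

\begin{prop}\label{known}
(i) For $p>2$ we have $U^2_h\subset V^2_h\subset U^p_h$. The $Q_{\le M}$ are
uniformly bounded on these spaces, and
\[
\|Q_{>M}f\|_2\lec M^{-1/2}\|f\|_{V^2_h},\qquad
\|Q_{>M}f\|_{L^p_tL^2_x}\lec M^{-1/p}\|f\|_{U^p_h}.
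\]
(ii) Let $F\in L^1([0,T);L^2)$. The $U^2_h$ norm of $\int_0^tU_h(t-s)F(s)ds$ on
$[0,T)$ is $\lec\sup\{|\iint F\bar v|:\|v\|_{V^2_h}\le1\}$. The same is true with
$U^2_h$ and $V^2_h$ exchanged.

\noindent(iii) A function $f$ on $[0,T)$ with $\|f\|_{V^2_h}\le1$ is a sum
$\sum_{m\ge0}f^m$, where $f^m$ is an $O(4^m)$-step wave of size $O(2^{-m})$. The
decomposition does not enlarge the spatial Fourier support.

\noindent(iv) For $p\ge2$ we have $\|u\|_{L^p_tL^q_x}\lec\|u\|_{U^p_S}$ if
$2/p+3/q=3/2$. For $2<p<\infty$ we have
$\|P_\la n\|_{L^p_tL^q_x}\lec\la^{2/p}\|n\|_{U^p_W}$ if $1/p+1/q=1/2$.
\end{prop}

See \cite[Section 2]{HHK} for (i)--(iii); the decomposition is in the proof of
Proposition 2.5 there. The last bound in (i) holds because an atom satisfies
$\|g(\cdot+s)-g\|_{L^p_tL^2_x}^p\lec|s|$ for $g=U_h(-t)f$. Part (iv) consists of
the Strichartz estimates \cite{KeT} applied to atoms.

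In the next definition $A\ge2$ is a parameter. We write $\lec_A$ when the
implicit constant is at most $A^C$ with an absolute $C$.

\begin{defn}
A \emph{patch} is a pair $(h,\Om)$, where $\Om\subset\R^3$ is a ball of radius
$r\le1$ and $|\p^\alpha h|\le Ar^{1-|\alpha|}$ on $6\Om$ for $1\le|\alpha|\le20$. A
wave \emph{on} the patch has phase $h$ and spatial Fourier support in $\Om$. A
\emph{bump} for the patch is a function $\psi\in C_c^\infty(2\Om)$ with
$|\p^\alpha\psi|\lec_Ar^{-|\alpha|}$ for $|\alpha|\le20$.

A family $\mathcal P$ of patches is \emph{transversal to} $(h,\Om)$ if
$r\ge1/A$, all members of $\mathcal P$ have radius at most $r$, and
\begin{equation}\label{det}
\left|\det\begin{pmatrix}H&p_2\\p_1^{T}&0\end{pmatrix}\right|\ge\frac1A
\end{equation}
for all $H$ in the convex hull of $\na^2h(6\Om)$ and all $p_1,p_2$ in the convex
hull $\mathcal V$ of
\[
\{\na h(\xi)-\na h'(\eta):\ \xi\in6\Om,\ \eta\in6\Om',\ (h',\Om')\in\mathcal P\}.
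\]
A \emph{weight} from $\mathcal P$ is a function $w=(\sum_i|F_i|^2)^{1/2}$, where
each $F_i$ is a free wave on a member of $\mathcal P$ and
$\sum_i\|F_i(0)\|_2^2\le1$.
\end{defn}

Condition \eqref{det} is familiar from bilinear restriction theory \cite{SL}. At
a point $\xi=|\xi|\om$ the modulus of the determinant equals
\begin{equation}\label{dets}
4|p_1\cdot p_2|\ \text{ if }h=\pm|\xi|^2,\qquad
|\xi|^{-2}|(p_1\cdot\om)(p_2\cdot\om)|\ \text{ if }h=\pm|\xi|.
\end{equation}

In the next three statements $\mathcal P$ is transversal to $(h,\Om)$, $\psi$ is
a bump for $(h,\Om)$, and $w,w'$ are weights from $\mathcal P$. For a fixed
smooth $\chi$ supported in $1/2\le|s|\le2$, put
\[
\D_RG(t)=\int\chi(s/R)\,U_h(s)\psi(D)G(t-s)\,ds .
\]

\begin{lem}\label{decay}
We have $\|w\D_Rw'\|\lec_AR^{-1}$ on $L^2(\R^{1+3})$.
\end{lem}

\begin{proof}
Write $wG=\sum_iF_i\cdot(\bar F_iG/w)$, and likewise for $w'$. By the
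Cauchy--Schwarz inequality it suffices to prove
\begin{equation}\label{quad}
|\LR{\D_R(F_2G_2),F_1G_1}|\lec_AR^{-1}\|\phi_1\|_2\|\phi_2\|_2\|G_1\|_2\|G_2\|_2
\end{equation}
for free waves $F_j=U_{h_j}(t)\phi_j$ on $(h_j,\Om_j)\in\mathcal P$.

Take space-time Fourier transforms with respect to $e^{i(x\cdot\xi-t\tau)}$. For
the rest of the proof $x$ and $y$ denote frequencies. Put
$\Sigma_j(x)=(h_j(x),x)$, and write the argument of the symbol of $\D_R$ as
$Z+\Sigma_1(x)+\Sigma_2(y)$ with $Z=(\tau,\zeta)\in\R^4$. The inner product in
\eqref{quad} becomes a constant times
\[
\iiint k_Z(x,y)\,\Big[\overline{\hat\phi_1(x)}\,\hat G_2(Z+\Sigma_1(x))\Big]
\Big[\hat\phi_2(y)\,\overline{\hat G_1(Z+\Sigma_2(y))}\Big]\,dx\,dy\,dZ,
\]
where
\begin{align*}
k_Z(x,y)&=\psi(\zeta+x+y)\int\chi(s/R)e^{-is\sigma(x,y)}ds,\\
\sigma(x,y)&=h(\zeta+x+y)-h_1(x)-h_2(y)-\tau .
\end{align*}
Note that $\phi_1$ is now paired with $G_2$, and $\phi_2$ with $G_1$. The two
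brackets have norms $c\|\phi_1\|_2\|G_2\|_2$ in $L^2_{Z,x}$ and
$c\|\phi_2\|_2\|G_1\|_2$ in $L^2_{Z,y}$. So \eqref{quad} follows if, for every
$Z$, the operator $L^2(\Om_2)\to L^2(\Om_1)$ with kernel $k_Z$ has norm
$\lec_AR^{-1}$. This is the usual bound for a Radon transform with nonzero
rotational curvature \cite[Chapter XI]{St}. We include the proof, since it has
to be uniform in the radius of $\Om_2$.

Let $\Om_2=B(y_0,r)$, and multiply $k_Z$ by a smooth cutoff in $y$ that is
adapted to $2\Om_2$ and equals $1$ on $\Om_2$. Only $x$ in the convex set
$O=\{x\in\Om_1:\zeta+x+y_0\in4\Om\}$ contribute. For $x\in O$ and $y\in2\Om_2$ we
have $\zeta+x+y\in6\Om$. Fix $x,x'\in O$ and put
$\gamma(y)=\sigma(x,y)-\sigma(x',y)$. The kernel of the operator times its
adjoint is
\[
\mathcal K(x,x')=Rr^3\int_{|q|\le4R}\iint
e^{-i\Psi}\,b\,d\tilde s\,d\tilde y\,dq,\qquad
\Psi=s\gamma(y)+q\sigma(x',y).
\]
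Here $s=R\tilde s$, $y=y_0+r\tilde y$, and $q$ is the difference of the two time
variables. The amplitude $b$ is supported in $|\tilde s|\sim1$,
$|\tilde y|\le2$, and its derivatives in $(\tilde s,\tilde y)$ are $\lec_A1$.

By the mean value formula,
\[
\p_{\tilde s}\Psi=R\gamma(y)=R\,p_1\cdot(x-x'),\qquad
\na_{\tilde y}\Psi=r\big(sH(x-x')+qp_2\big)
\]
with $H,p_1,p_2$ as in \eqref{det}. The matrix in \eqref{det} has an inverse of
norm $\lec_A1$, and $r\le1$. Hence $|\na\Psi|\gec_Ar(R|x-x'|+|q|)$. Since
$|\gamma(y)-\gamma(y_0)|\lec_Ar|x-x'|$, we even have
\[
|\na\Psi|\gec_A\Theta:=rR|x-x'|+r|q|+R|\gamma(y_0)| .
\]
The function $h_2$ cancels in $\gamma$, so all derivatives of $\Psi$ of orders
$1$ to $10$ are $\lec_A\Theta$. Integration by parts bounds the inner integral
by $\LR\Theta^{-8}$. Therefore
\[
|\mathcal K(x,x')|\lec_ARr^2\LR{rR|x-x'|}^{-3}
\LR{R(\sigma(x,y_0)-\sigma(x',y_0))}^{-2}.
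\]
By \eqref{det}, the convex set $\mathcal V$ has distance $\gec_A1$ from the
origin. So there is a unit vector $e$ with $e\cdot\na_x\sigma(\cdot,y_0)\gec_A1$
on $O$. Integrating in $x'$ first along $e$ and then over $e^\perp$, we get
\[
\int_O|\mathcal K(x,x')|\,dx'\lec_ARr^2\cdot R^{-1}(rR)^{-2}=R^{-2}.
\]
Schur's test completes the proof.
\end{proof}

We sum over $R$ by decomposing the weights into level sets, in the manner of
Keel and Tao \cite{KeT} and Bak and Seeger \cite{BS}.

\begin{lem}\label{level}
Let $a,b>0$, $E\subset\{w\ge a\}$ and $E'\subset\{w'\ge b\}$. Then
\begin{gather}
(ab)^{1/2}\|\1_E\D_R\1_{E'}\|\lec_A
\min\{(aR)^{1/2},(bR)^{1/2},(ab)^{-1/2}R^{-1}\},\label{lev1}\\
\sum_R(ab)^{1/2}\|\1_E\D_R\1_{E'}\|\lec_A\min\{a/b,b/a\}^{1/6}.\label{lev2}
\end{gather}
\end{lem}

\begin{proof}
The last bound in \eqref{lev1} follows from Lemma \ref{decay}. Together with
$\|\D_R\|\lec_AR$ it gives
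\[
\sum_R\|\1_E\D_R\1_E\|\lec_A\sum_R\min\{R,a^{-2}R^{-1}\}\lec a^{-1}.
\]
Apply this to the bump $|\psi|^2$ and to a $\chi$ with $\sum_R\chi(s/R)=1$. By
$TT^*$,
\[
\|\1_EU_h(t)\psi(D)\phi\|_2\lec_Aa^{-1/2}\|\phi\|_2 .
\]
If $G$ is supported in a time interval of length $R$, Minkowski's inequality now
gives $\|\1_E\D_RG\|_2\lec_A(R/a)^{1/2}\|G\|_2$. This extends to all $G$, because
$\D_R$ enlarges time supports by at most $2R$. We have proved the second bound
in \eqref{lev1}, and the first follows by taking adjoints. Summing \eqref{lev1}
over $R$ gives \eqref{lev2}.
\end{proof}

\begin{prop}\label{weighted}
We have $\|w^{1/2}U_h(t)\psi(D)\phi\|_2\lec_A\|\phi\|_2$ and
\[
\Big\|w^{1/2}\int_{-\infty}^tU_h(t-s)\psi(D)\big((w')^{1/2}G\big)(s)\,ds\Big\|_2
\lec_A\|G\|_2 .
\]
\end{prop}

\begin{proof}
For suitable $\chi$, the retarded integral equals $\sum_R\D_R$, and so does the
integral over all $s$. Split $w$ and $w'$ into dyadic level sets and use
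\eqref{lev2} with Schur's test. This proves the second estimate, and by $TT^*$
also the first.
\end{proof}

A $U^2$ atom on a patch is bounded pointwise by a weight. Suppose that $f_2,f_3$
are $U^2$ atoms on two patches, each transversal to the other. Then Proposition
\ref{weighted} gives $\iint(|f_2||f_3|^2+|f_2|^2|f_3|)\lec_A1$. Hence, for all
$U^2$ functions on these patches,
\begin{equation}\label{bil}
\|f_2f_3\|_{L^{3/2}(\R^{1+3})}\lec_A\|f_2\|_{U^2}\|f_3\|_{U^2}.
\end{equation}
For the paraboloid, \eqref{bil} is the endpoint of Tao's bilinear restriction
theorem \cite{Ta} in $\R^4$. That endpoint is treated by other methods in
\cite{JL,Y}. For the transfer of bilinear restriction estimates to variation
norms, see \cite{CH}.

A $J$-step wave of size $1$ is bounded by $J^{1/2}$ times a weight. In order to
use Proposition \ref{known} (iii) we need a smaller power of $J$.

\begin{lem}\label{steps}
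Let $\pi_1,\pi_2,\pi_3$ be patches such that $\{\pi_i\}$ is transversal to
$\pi_j$ whenever $j\in\{2,3\}$ and $i\ne j$. If $f_j$ is on $\pi_j$ and $f_1$ is a
$J$-step wave of size $1$, then
\[
\iint|f_1f_2f_3|\lec_AJ^{1/3}\|f_2\|_{U^2}\|f_3\|_{U^2}.
\]
\end{lem}

\begin{proof}
Let $I_k$ be the intervals of $f_1$. For $a\in2^\Z$, let $E_a$ be the set where
$a\le|f_1|<2a$ and $t$ lies in an interval with $|I_k|\ge1/a$. Outside
$E=\bigcup_aE_a$ we have $|f_1|\le2/|I_k|$ for $t\in I_k$. Since
$\|f_1(t)\|_2\le1$, it follows that $\iint_{E^c}|f_1|^3\le2J$. By \eqref{bil}, the
integral over $E^c$ is as claimed.

A time interval of length $5R$ meets at most $\nu\lec\min\{J,1+aR\}$ of the $I_k$
with $|I_k|\ge1/a$. On such an interval $a\1_{E_a}$ is at most $\nu^{1/2}$ times a
weight. Let $\D_R$ belong to $\pi_j=(h,\Om)$, $j\in\{2,3\}$. Then Lemma \ref{decay}
gives
\[
\sum_Ra\|\1_{E_a}\D_R\1_{E_a}\|\lec_A
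\sum_R\min\Big\{aR,\frac{\min\{J,1+aR\}}{aR}\Big\}\lec\log(2+J).
\]
Put $B_a=a^{1/2}\1_{E_a}U_h(t)\psi(D)$, where $\psi=1$ on $\Om$. The last bound,
and \eqref{lev2} at the levels $aJ^{-1/2}$ and $bJ^{-1/2}$, show that
\[
\|B_aB_b^*\|\lec_A\min\big\{\log(2+J),\ J^{1/2}\min\{a/b,b/a\}^{1/6}\big\}.
\]
By Schur's test, $\iint_E|f_1||f_j|^2\lec_A\log^2(2+J)\|f_j\|_{U^2}^2$. This holds
first for free $f_j$ and then for atoms. The Cauchy--Schwarz inequality now
bounds the integral over $E$.
\end{proof}

We turn to the solution spaces. Fix $c_0=10^{-3}$ and $N_0=2^{10}$. For a
Schr\"odinger function we write $u_N=P_Nu$ if $N>N_0$, and $u_{N_0}=P_{\le N_0}u$.

\begin{defn}
Let $N>N_0$. Denote by $\mathcal W_N$ the set of functions
$w=(\sum_i|W(t)\phi_i|^2)^{1/2}$ with $\sum_i\|\phi_i\|_2^2\le1$, where $\hat\phi_i$
is supported in a ball $B(\eta_i,r_i)$ with $r_i\le\min\{c_0N,|\eta_i|/12\}$. Put
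\[
\|u\|_{K_N}=N^{1/4}\sup_{w\in\mathcal W_N}\|w^{1/2}u\|_2 .
\]
The space $X_N$ consists of the functions on $[0,T)$ with Fourier support in
$N/2\le|\xi|\le2N$ and finite norm
\[
\|u\|_{X_N}^2=\|u\|_{V^2_S}^2+\sup\sum_k
\big\|\1_{I_k}\big(u-S(t-t_{k-1})u(t_{k-1})\big)\big\|_{K_N}^2 .
\]
The supremum is over finite partitions of $[0,T)$ into intervals
$I_k=[t_{k-1},t_k)$. We set $\widetilde X_N=X_N$. For $N=N_0$ we set
$X_{N_0}=U^2_S$ and $\widetilde X_{N_0}=V^2_S$, with Fourier support in
$|\xi|\le2N_0$.
\end{defn}

Rescale by $(t,x)\mapsto(N^2t,Nx)$. The wave phase becomes $|\eta|/N$, and the
balls in the definition become a family of patches. By \eqref{dets}, this family
is transversal to $(|\xi|^2,B(\xi_0,c_0))$ for $1/4\le|\xi_0|\le4$, with an
absolute $A$. Indeed, all relative velocities lie within $12c_0+1/N$ of $2\xi_0$.
So Proposition \ref{weighted} and a finite partition of unity give
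\begin{equation}\label{KN}
\|S(t)\phi\|_{K_N}\lec\|\phi\|_2,\qquad
\Big\|\int_{-\infty}^tS(t-s)P_N(w^{1/2}g)\,ds\Big\|_{K_N\cap L^\infty_tL^2_x}
\lec N^{-1/4}\|g\|_2
\end{equation}
for $N>N_0$, $w\in\mathcal W_N$ and $\hat\phi$ supported in $N/2\le|\xi|\le2N$.

\begin{lem}\label{XN}
(i) If $N>N_0$, then $\|u\|_{K_N}\lec\|u\|_{X_N}\lec\|u\|_{U^2_S}$.

\noindent(ii) Let $N>N_0$, and let $I_1,\dots,I_J$ partition $[0,T)$. Every
$u\in X_N$ is a sum $u'+u''$ with
\[
\|u'\|_{U^2_S}\lec\log(2+J)\|u\|_{X_N},\qquad
\sum_k\|\1_{I_k}u''\|_{K_N}^2\le\|u\|_{X_N}^2 .
\]
(iii) If $N\ge N_0$ and $F\in L^1([0,T);L^2)$, then
\[
\Big\|\int_0^tS(t-s)F_N(s)\,ds\Big\|_{X_N}\lec
\sup_{\|v\|_{\widetilde X_N}\le1}\Big|\iint F\bar v\Big| .
\]
\end{lem}

\begin{proof}
The first inequality in (i) follows from the trivial partition and \eqref{KN}.
Next, for $N>N_0$ and disjoint intervals $I'_j$,
\begin{equation}\label{glue}
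\Big\|\sum_j\1_{I'_j}v_j\Big\|_{X_N}^2\lec\sum_j\|v_j\|_{X_N}^2 .
\end{equation}
To see this, take a partition $\{I_k\}$. The $I_k$ whose closure lies in one
$I'_j$ are controlled by $\|v_j\|_{X_N}$. Any other $I_k$ contributes at most a
constant times the sum of $\|v_j\|_{K_N}^2+\|v_j\|_{L^\infty_tL^2_x}^2$ over the
$I'_j$ that meet its closure. Each $j$ occurs in $O(1)$ such sums. The second
inequality in (i) is \eqref{glue} for free waves $v_j$.

For (ii) let $\|u\|_{X_N}=1$ and $u'=\sum_k\1_{I_k}S(t-t_{k-1})u(t_{k-1})$. The
bound on $u''$ holds by definition, and $\|u'\|_{V^2_S}\lec1$. Decompose $u'$ by
Proposition \ref{known} (iii). Each term with $4^m\le J$ has $U^2_S$ norm $O(1)$.
What remains is an $O(J)$-step wave of size $O(J^{-1/2})$, which also has $U^2_S$
norm $O(1)$.

In (iii), the case $N=N_0$ and the $V^2_S$ part of the norm follow from
Proposition \ref{known} (ii) and from (i). By duality, the other part of the norm
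is the supremum of $|\iint F\bar v|$ over
\[
v=\sum_k\1_{I_k}v_k,\qquad v_k=N^{1/4}\int_t^TS(t-s)P_N(w_k^{1/2}g_k)\,ds,
\]
where $w_k\in\mathcal W_N$, $g_k$ is supported in $I_k$ and
$\sum\|g_k\|_2^2\le1$. On any interval $[t',t'')$, \eqref{KN} bounds
$v_k-S(t-t')v_k(t')$ in $K_N\cap L^\infty_tL^2_x$ by $\|\1_{[t',t'')}g_k\|_2$. Thus
$\|v_k\|_{X_N}\lec\|g_k\|_2$, and $\|v\|_{X_N}\lec1$ by \eqref{glue}.
\end{proof}

Let $\La(n,u,v)$ denote either $\iint nu\bar v$ or $\iint\bar nu\bar v$. In the
rest of this section $n$ has Fourier support in $\la/2\le|\xi|\le2\la$.

\begin{lem}\label{high}
Let $N_0\le N_1\le N_2$ and
$\|n\|_{V^2_W}=\|u\|_{\widetilde X_{N_1}}=\|v\|_{\widetilde X_{N_2}}=1$.

\noindent(i) If $N_1>N_0$ and $N_2<32N_1$, then
$|\La(n,u,v)|\lec N_2^{-1/2}\log(2+N_2/\la)$.

\noindent(ii) If $N_2\ge32N_1$, then
$|\La(n,u,v)|\lec\min\{N_1^{1/2}N_2^{-1}\|u\|_{X_{N_1}},\ N_1^{1/4}N_2^{-3/4}\}$.
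\end{lem}

\begin{proof}
(i) We may assume that $\la\lec N:=N_2$. A free wave of size $1$ and frequency
$\la$ is then bounded by a constant times an element of
$\mathcal W_{N_1}\cap\mathcal W_{N_2}$. Suppose first that $n$ is a $J$-step wave
of size $1$. Then $|n|\lec J^{1/2}w$ for such an element $w$, and so
\begin{equation}\label{J1}
|\La(n,u,v)|\lec N^{-1/2}J^{1/2}.
\end{equation}

Split $u$ and $v$ by Lemma \ref{XN} (ii), using the intervals of $n$. We have
\[
\iint|n||u''|^2\lec N^{-1/2},\qquad
\iint|n||u'|^2\lec N^{-1/2}J^{1/2}\log^2(2+J),
\]
and the same for $v$. So the three terms that contain $u''$ or $v''$ are
$\lec N^{-1/2}J^{1/4}\log(2+J)$.

For $\La(n,u',v')$, rescale $N$ to $1$ and put $\kappa=\la/N$. Cut all three
frequency supports into cubes of diameter $c\kappa$, with $c$ small. At most
$(2+1/\kappa)^C$ triples of cubes contribute. In each of them the two
Schr\"odinger frequencies have distance $\sim\kappa$, and the Schr\"odinger speeds
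are $\sim1$ and much larger than the wave speed. By \eqref{dets}, Lemma
\ref{steps} applies with $A=(2+1/\kappa)^C$. Altogether,
\begin{equation}\label{J2}
|\La(n,u,v)|\lec N^{-1/2}(2+N/\la)^CJ^{1/3}\log^2(2+J).
\end{equation}
For general $n$, Proposition \ref{known} (iii), \eqref{J1} and \eqref{J2} give
\[
N^{1/2}|\La(n,u,v)|\lec\sum_{m\ge0}\min\{1,(2+N/\la)^C(1+m)^22^{-m/3}\}
\lec\log(2+N/\la).
\]

(ii) We may assume that $\la\sim N_2$. We claim that
\begin{equation}\label{L2}
\|nu\|_2\lec N_1^{1/2}\|u\|_{X_{N_1}},\qquad
\|P_{\le4N_1}(n\bar v)\|_2+\|P_{\le4N_1}(nv)\|_2\lec N_1^{1/2}.
\end{equation}
By Proposition \ref{known} (iii), it is enough to prove this for a $J$-step wave
$n$ of size $1$, with a loss of $\log(2+J)$. Split $u$ and $v$ as before, taking
$u'=u$ if $N_1=N_0$. For $u'$ and $v'$ use $n\in L^\infty_tL^2_x$, the embedding
$U^2_S\subset L^2_tL^6_x$ and Bernstein's inequality.

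For $u''$, decompose $n$ on $I_k$ into frequency cubes of side $c_0N_1$. The
square function $w$ of the pieces is in $\mathcal W_{N_1}$, and
$w\lec N_1^{3/2}$. By almost orthogonality,
\[
\|\1_{I_k}nu''\|_2\lec\|\1_{I_k}wu''\|_2\lec N_1^{1/2}\|\1_{I_k}u''\|_{K_{N_1}}.
\]
For $v''$, Bernstein's and H\"older's inequalities bound the contribution of
$I_k$ by
\[
N_1^{3/4}\big\||n|^{1/2}\big\|_{L^\infty_tL^4_x}\big\|\1_{I_k}|n|^{1/2}v''\big\|_2
\lec N_1^{3/4}N_2^{-1/4}\|\1_{I_k}v''\|_{K_{N_2}}.
\]
Summing the squares over $k$ proves \eqref{L2}. If $N_1=N_0$, we also have
\begin{equation}\label{L2b}
\|nu\|_2\le\|n\|_{L^8_tL^{8/3}_x}\|u\|_{L^{8/3}_tL^8_x}
\lec N_2^{1/4}\|u\|_{V^2_S}.
\end{equation}

Let $Q=Q_{>M}$ with $M=N_2^2/64$, and put $n^*=n-Qn$. If $\xi_1,\xi_2$ are
frequencies of $u,v$, then $|\xi_2|^2-|\xi_1|^2-|\xi_2-\xi_1|>6M$. Therefore
$\La(n^*,u-Qu,v-Qv)=0$, and
\[
\La(n,u,v)=\La(Qn,u,v)+\La(n^*,u,Qv)+\La(n^*,Qu,v)-\La(n^*,Qu,Qv).
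\]
Each of $Qn,Qu,Qv$ has $L^2$ norm $\lec N_2^{-1}$. In the first term use
$\|u\|_{L^4_tL^6_x}\|v\|_{L^4_tL^3_x}\lec N_1^{1/2}$. In the second and third use
\eqref{L2} and \eqref{L2b} for $\1_{[0,T)}n^*$. The fourth is
$\lec N_1^{3/2}N_2^{-2}$ by Bernstein's inequality.
\end{proof}

For bounded frequencies we use a symmetric notation. Write
$\La=\iint f_1f_2f_3$, where $f_1$ is $n$ or $\bar n$, $f_2=u$ and $f_3=\bar v$.
The phases are $h_1=\pm|\xi|$, $h_2=|\xi|^2$ and $h_3=-|\xi|^2$. If
$\xi_1+\xi_2+\xi_3=0$ and $\xi_1=r\om$ with $|\om|=1$, then
\begin{equation}\label{Phi}
\Phi:=h_1(\xi_1)+h_2(\xi_2)+h_3(\xi_3)=r(\pm1-2\xi_2\cdot\om-r).
\end{equation}
The next lemma is a convolution estimate of the kind used in \cite{BH,BHHT}. In
three dimensions it follows from the Cauchy--Schwarz inequality for measures
given by delta functions, as in \cite{Fo}.

\begin{lem}\label{conv}
There is $c>0$ with the following property. If $|\sigma|\le c\la$, $g_j\ge0$, and
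$g_1$ is supported in $\la/4\le|\xi|\le4\la$, then
\[
\int_{\xi_1+\xi_2+\xi_3=0}\delta(\Phi-\sigma)\,g_1(\xi_1)g_2(\xi_2)g_3(\xi_3)
\lec\|g_1\|_2\|g_2\|_2\|g_3\|_2 .
\]
\end{lem}

\begin{proof}
Put $g(\xi)=g_3(-\xi)$. By almost orthogonality we may assume that $g_2$ and $g$
are supported in one cube of side $O(\la)$. After the Cauchy--Schwarz inequality
in $\xi_1$, we have to estimate
\[
\iiint\delta(\Phi(\xi_1,\xi)-\sigma)\,\delta(\Phi(\xi_1,\xi')-\sigma)\,
g_2(\xi)g(\xi+\xi_1)g_2(\xi')g(\xi'+\xi_1)\,d\xi\,d\xi'\,d\xi_1,
\]
where $\la/4\le|\xi_1|\le4\la$. By the arithmetic--geometric mean inequality and
symmetry, the product of the four functions may be replaced by $g(a)^2g_2(b)^2$
with $a=\xi+\xi_1$ and $b=\xi'$. By \eqref{Phi}, it remains to bound
\[
\int_{S^2}\int_{\la/4}^{4\la}\delta\Big(2a\cdot\om-r+\frac\sigma r\mp1\Big)
\delta\Big(2b\cdot\om+r+\frac\sigma r\mp1\Big)\,dr\,d\om
\]
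uniformly for $|a-b|\lec\la$. The difference of the two arguments forces
$r=(a-b)\cdot\om$. So the integral is at most
\[
\int_{S^2}\delta\big((a+b)\cdot\om+e(\om)\mp1\big)\,d\om,\qquad
e(\om)=\frac\sigma\la\,\vartheta\Big(\frac{(a-b)\cdot\om}\la\Big),
\]
where $\vartheta\in C_c^\infty(\R)$ equals $1/r$ on $[1/4,4]$. We have
$\|e\|_{C^2}\lec c$. Hence the integral vanishes unless $|a+b|\ge1/2$. In that
case $(a+b)\cdot\om+e(\om)$ is $|a+b|$ times a small $C^2$ perturbation of a
height function. Away from the poles, its derivative along meridians has modulus
$\gec1$. Near each pole it has a nondegenerate extremum, and at distance $\rho$
from that point its radial derivative has modulus $\gec\rho$. Both regions
contribute $O(1)$.
\end{proof}

\begin{lem}\label{low}
If $u$ and $v$ have Fourier support in $|\xi|\le64N_0$, then
\[
|\La(n,u,v)|\lec\log^{7/2}(2+1/\la)\,\|n\|_{V^2_W}\|u\|_{V^2_S}\|v\|_{V^2_S}.
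\]
\end{lem}

\begin{proof}
We may assume that $\la\lec1$. Put $L=2+1/\la$ and $\ell=\log L$, and write
$U_j=U_{h_j}$.

\emph{Step 1: localization.} Take a smooth nonnegative partition of unity on
$\R^3$, subordinate to a lattice of balls of radius $L^{-C_0}$ with $C_0$ large.
For a triple $\tau=(\Om_{1,\tau},\Om_{2,\tau},\Om_{3,\tau})$ of these balls, let
$\psi_{j,\tau}$ be the corresponding cutoffs and $f_{j,\tau}=\psi_{j,\tau}(D)f_j$.
Then $\La=\sum_\tau\iint f_{1,\tau}f_{2,\tau}f_{3,\tau}$. We keep only the triples
that contain a point $(\xi_1,\xi_2,\xi_3)$ with sum zero in the given frequency
ranges, and we fix one such point in each. There are at most $L^C$ of them. Call
$\tau$ \emph{resonant} if $|\Phi|\le\la^2/8$ at its point. On the other triples
$\la^2/16\le|\Phi|\lec1$.

Put $p_{ij}=\na h_i(\xi_i)-\na h_j(\xi_j)$. By \eqref{Phi},
\[
p_{32}\cdot\om=2r,\qquad p_{21}\cdot\om=-r-\Phi/r,\qquad
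p_{31}\cdot\om=r-\Phi/r .
\]
For a resonant triple these numbers have fixed signs and modulus at least
$\la/4$. Divide the resonant triples into $O(1)$ \emph{classes}, in each of which
the direction of every $p_{ij}$ varies by at most $1/10$. If $C_0$ is large,
\eqref{dets} gives the following property with $A=L^C$.
\begin{itemize}
\item[(T)] Let $i\ne j$, and let $\tau$ be resonant. Consider the $\tau'$ in the
class of $\tau$ for which $\Om_{j,\tau'}$ meets $\Om_{j,\tau}$. Their patches
$(h_i,\Om_{i,\tau'})$ form a family transversal to $(h_j,\Om_{j,\tau})$.
\end{itemize}
Below, $(i,j,l)$ is an arbitrary permutation of $(1,2,3)$.

\emph{Step 2: a bound with a power of $L$.} If $f_l$ is a $J$-step wave of size
$1$, then
\begin{equation}\label{poly}
|\La|\le L^CJ^{3/8}\|f_i\|_{U^2}\|f_j\|_{U^2}.
\end{equation}
For resonant triples this follows from (T) and Lemma \ref{steps}. In a
nonresonant triple, one factor has modulation $\gec\la^2$, and we place it in
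$L^{8/3}_tL^2_x$. Of the other two, a Schr\"odinger factor goes in
$L^{8/3}_tL^4_x$ and the last factor in $L^4_{t,x}$. By Proposition \ref{known},
the result is at most $L^C$ times the product of the three $U^{8/3}$ norms.

\emph{Step 3: two free waves.} Let $f_i$ and $f_j=U_j(t)\phi$ be free waves of
size $1$. We claim that
\begin{equation}\label{logb}
|\La|\lec\ell^{3/2}\|f_l\|_{U^2}.
\end{equation}
The contribution of a set $\mathcal T$ of triples is
$\int\LR{U_l(-t)f_l(t),G(t)}dt$, where
\[
G(t)=U_l(-t)\sum_{\tau\in\mathcal T}\psi_{l,\tau}(D)\,
\overline{f_{i,\tau}f_{j,\tau}}(t).
\]
So it suffices to prove $\|G\|_*\lec\ell^{3/2}$, where
\[
\|G\|_*^2=\sup\sum_k\Big\|\int_{I_k}G\,dt\Big\|_2^2
\]
and the supremum is over finite families of disjoint bounded intervals. Let the
operators $Q$ act on $G$ as multipliers in time. By Proposition \ref{known} (i)
and duality,
\begin{equation}\label{star}
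\|Q_{>M}G\|_*\lec\min\{\|G\|_*,M^{-1/2}\|G\|_2\},\qquad
\|Q_MG\|_*\lec M^{-1/2}\|Q_MG\|_2 .
\end{equation}
For every $\mathcal T$, every $\phi\in L^2$ and every $M$, the Fourier transform
of $G$ in time satisfies
\begin{equation}\label{Ghat}
\int_{|\sigma|\le M}\|\hat G(\sigma)\|_2^2\,d\sigma\lec M\|\phi\|_2^2 .
\end{equation}
Indeed, the symbol $\sum_{\tau\in\mathcal T}\psi_{1,\tau}\psi_{2,\tau}\psi_{3,\tau}$
lies in $[0,1]$. We may therefore replace the Fourier transforms of the data by
their moduli, and the symbol by the indicator of $\la/4\le|\xi_1|\le4\la$. For
$M\le c\la$, \eqref{Ghat} now follows from Lemma \ref{conv}. For larger $M$ it
follows from $\|G\|_2\lec\la^{1/2}\|\phi\|_2$. To get the last bound, localize
$\xi_2$ and $-\xi_3$ to a cube of side $O(\la)$ by almost orthogonality. Then put
a free Schr\"odinger factor in $L^2_tL^\infty_x$, at the cost $\la^{1/2}$, and the
other free factor in $L^\infty_tL^2_x$.

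By \eqref{star} and \eqref{Ghat},
\begin{equation}\label{oneM}
\|Q_MG\|_*\lec\|\phi\|_2\qquad\text{for every }M.
\end{equation}
If $\mathcal T$ is the set of nonresonant triples, only $O(\ell)$ values of $M$
occur, and $\|G\|_*\lec\ell$. In Steps 4 and 5, $\mathcal T$ is a class of resonant
triples.

\emph{Step 4: separation of scales.} Put $w_\tau=|f_{i,\tau}|$ and
$E_{m,\tau}=\{2^{-m}\le w_\tau<2^{1-m}\}$ for $m\in\Z$. These sets are empty for
$m\le-C$. For $\nu\in\{j,l\}$ define
\[
B^\nu_m:L^2(\R^3)\to\ell^2(\mathcal T;L^2(\R^{1+3})),\qquad
B^\nu_m\varphi=\big(w_\tau^{1/2}\1_{E_{m,\tau}}U_\nu(t)\psi_{\nu,\tau}(D)\varphi\big)_\tau .
\]
Apply (T) and \eqref{lev2}, with the bump $\psi_{\nu,\tau}\psi_{\nu,\tau'}$, to
each matrix entry. This gives
\begin{equation}\label{BB}
\|B^\nu_m(B^\nu_{m'})^*\|\le L^C2^{-|m-m'|/6}.
\end{equation}
Consider the bounded nonnegative operator
\[
\mathcal A=\sum_m2^{-m/8}(B^j_m)^*B^j_m ,
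\]
and let $\Pi_q$, $q\in\Z$, be its spectral projection for
$(2^{-(q+1)/8},2^{-q/8}]$. From $(B^j_m)^*B^j_m\le2^{m/8}\mathcal A$ we get
$\|B^j_m\Pi_q\|\le2^{(m-q)/16}$. From \eqref{BB} we get
$\|B^j_m\Pi_q\|\le2^{(q+1)/8}\|B^j_m\mathcal A\|\le L^C2^{(q-m)/8}$. Hence
\[
\|B^j_m\Pi_q\|\le L^C2^{-|m-q|/16}.
\]

Let $G^q$ be $G$ with $\phi$ replaced by $\Pi_q\phi$, and put
$c_q=\|\Pi_q\phi\|_2$. The kernel of $\mathcal A$ contributes nothing to $G$, so
$G=\sum_qG^q$ and $\sum_qc_q^2\le1$. Inserting $\1_{E_{m,\tau}}$ in front of the
product that defines $G^q$, we obtain $G^q=\sum_mG^{q,m}$. For bounded and
integrable $\theta(t)$ we have
\[
\int\theta\,G^{q,m}dt=(B^l_m)^*(\theta g^{q,m}),
\]
where $g^{q,m}$ has the same modulus as $B^j_m\Pi_q\phi$. Thus
\begin{equation}\label{Gqm}
\|g^{q,m}\|_2+\|G^{q,m}\|_*+2^{m/2}\|G^{q,m}\|_2\le L^C2^{-|m-q|/16}c_q .
\end{equation}
By \eqref{BB} and \eqref{Gqm}, for any disjoint intervals $I_k$,
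\[
\sum_k\Big|\Big\langle\int_{I_k}G^q,\int_{I_k}G^{q'}\Big\rangle\Big|
\le L^C2^{-|q-q'|/20}c_qc_{q'} .
\]
In Step 5 we show that $\|G^q\|_*\lec\ell c_q$. It follows that
\[
\|G\|_*^2\lec\sum_{q,q'}\min\{\ell^2,L^C2^{-|q-q'|/20}\}c_qc_{q'}\lec\ell^3,
\]
which proves \eqref{logb}.

\emph{Step 5: a single scale.} We may assume that $c_q=1$. Let
$\Gamma\sim L^{C_1}$ be dyadic, with $C_1$ large. Put $M_1=2^{-q}\Gamma^{-2}$ and
$M_2=2^{-q}\Gamma^2$. By \eqref{oneM}, the terms $Q_MG^q$ with $M_1<M\le M_2$
contribute $O(\ell)$. For the high frequencies, \eqref{star} and \eqref{Gqm} give
\[
\|Q_{>M_2}G^q\|_*\lec L^C\sum_m2^{-|m-q|/16}\min\{1,(2^mM_2)^{-1/2}\}
\lec L^C\Gamma^{-1/8}\le1 .
\]

It remains to estimate $Q_{\le M_1}G^q$. Fix disjoint intervals $I_k$ and put
$\theta_k=Q_{\le M_1}\1_{I_k}$. These functions have Fourier support in
$[-2M_1,2M_1]$, and $\sum_k|\theta_k|^2\lec1$. We have
\[
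\sum_k\Big\|\int_{I_k}Q_{\le M_1}G^q\Big\|_2^2
=\sum_k\iint\LR{\theta_kG^q(t),\theta_kG^q(t')}\,dt\,dt' .
\]
Split the double integral with a smooth cutoff $\chi_0(M_1(t-t'))$, where
$\chi_0\in C_c^\infty((-2,2))$ equals $1$ on $[-1,1]$. For $M\ge M_1$, the
restriction of $\widehat{\theta_kG^q}$ to $|\sigma|\le M$ depends only on that of
$\hat G^q$ to $|\sigma|\le3M$. By Plancherel's theorem and \eqref{Ghat}, the part
with the factor $\chi_0$ is therefore
\[
\lec\sum_k\int\frac{|\hat\chi_0(\sigma/M_1)|}{M_1}
\|\widehat{\theta_kG^q}(\sigma)\|_2^2\,d\sigma
\lec\sum_{M\ge M_1}\frac1{M_1}\Big(\frac{M_1}M\Big)^2M\lec1 .
\]
In the part with the factor $1-\chi_0$, expand both copies of $G^q$ in $m$. Only
the terms $\D_R$ of $B^l_m(B^l_{m'})^*$ with $R\ge1/M_1$ remain. By Lemma
\ref{level}, their sum has norm at most $L^C\min\{1,2^{(m+m')/2}M_1\}$. By
\eqref{Gqm}, this part is
\[
\lec L^C\sum_{m,m'}2^{-(|m-q|+|m'-q|)/16}\big(2^{(m+m')/2}M_1\big)^{1/16}
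\lec L^C\Gamma^{-1/8}\le1 .
\]

\emph{Step 6: passage to $V^2$.} Let each $f_\nu$ have $V^2$ norm $1$, and
decompose it by Proposition \ref{known} (iii). Consider the term with factors
$f_i^{m_i},f_j^{m_j},f_l^{m_l}$, where $m_i\le m_j\le m_l$. By \eqref{poly} it is
at most $L^C2^{-m_l/4}$.

On the other hand, there is a partition of $[0,T)$ into $O(4^{m_j})$ intervals
$I_k$ on each of which the first two factors are free. Counting steps, we find
\[
\sum_k\|\1_{I_k}f_l^{m_l}\|_{U^2}^2\lec(4^{m_l}+4^{m_j})4^{-m_l}\lec1 .
\]
By \eqref{logb} and the Cauchy--Schwarz inequality in $k$, the term is
$\lec\ell^{3/2}2^{-m_i-m_j}2^{m_j}$. Hence
\[
|\La|\lec\sum_{m_i\le m_j\le m_l}\min\{\ell^{3/2}2^{-m_i},L^C2^{-m_l/4}\}
\lec\ell^{7/2}.\qedhere
\]
\end{proof}

\section{Bilinear estimates}

If $\HH=\dot H^{-1/2}$, let $\mu(r)=r^{-1/2}$ for all $r>0$. Otherwise let $\mu$
be as in Section 1. For continuous functions on $[0,T)$ put
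\begin{gather*}
\|u\|_{X^k}^2=\sum_{N\ge N_0}N^{2k}\|u_N\|_{X_N}^2,\qquad X=X^0,\\
\|n\|_Y^2=\sum_\la\mu(\la)^2\|P_\la n\|_{V^2_W}^2,\qquad
\|n\|_{\dot Y^l}^2=\sum_\la\la^{2l}\|P_\la n\|_{V^2_W}^2 .
\end{gather*}
Then $X^k$ and $Y$ are Banach spaces of bounded continuous functions with values
in $H^k$ and $\HH$. They contain the free solutions with data in these spaces,
and $\dot Y^{-1/2}\subset Y$. The Duhamel terms are
\[
I_S(n,u)=-i\int_0^tS(t-s)\big((\re n)u\big)\,ds,\qquad
I_W(u,v)=-i\int_0^tW(t-s)|\na|(u\bar v)\,ds .
\]
At this regularity we define them by decomposing both arguments dyadically. The
proof below shows that the sums converge absolutely at each output frequency.

\begin{prop}\label{BE}
Uniformly in $0<T<\infty$,
\begin{align}
\|I_S(n,u)\|_X&\lec\|n\|_Y\|u\|_X,\label{BE1}\\
\|I_W(u,v)\|_{\dot Y^{-1/2}}&\lec\|u\|_X\|v\|_X,\label{BE2}\\
\|I_S(n,u)\|_{X^1}&\lec\|n\|_Y\|u\|_{X^1}
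 +\|n\|_{\dot Y^0}\|u\|_X^{1/2}\|u\|_{X^1}^{1/2},\label{BE3}\\
\|I_W(u,u)\|_{\dot Y^0}&\lec\|u\|_X^{3/2}\|u\|_{X^1}^{1/2}.\label{BE4}
\end{align}
\end{prop}

\begin{proof}
Put $a_N=\|u_N\|_{X_N}$, $a'_N=\|v_N\|_{X_N}$ and $b_\la=\|P_\la n\|_{V^2_W}$. By
Lemma \ref{XN} (iii) and Lemmas \ref{high} and \ref{low}, we have
$\|I_S(n,u)_N\|_{X_N}\lec J_1+J_2+J_3$, where
\begin{gather*}
J_1=\sum_{N'\sim N}a_{N'}\sum_{\la\lec N}N^{-1/2}\log^{7/2}(2+N/\la)\,b_\la,\\
J_2=\sum_{\la\sim N}\frac{b_\la}N\sum_{N'\le N}(N')^{1/2}a_{N'},\qquad
J_3=\sum_{\la\sim N'\ge N}N^{1/4}(N')^{-3/4}b_\la a_{N'} .
\end{gather*}
The inner sum in $J_1$ is $\lec\|n\|_Y$. For $\la\ge1$ this comes from the factor
$(\la/N)^{1/2}$. For $\la<1$ use $\log(2+N/\la)\lec\log N\cdot\log(2+1/\la)$, the
Cauchy--Schwarz inequality and
\[
\sum_{\la<1}\mu(\la)^{-2}\log^7(2+1/\la)<\infty .
\]
Moreover,
\begin{equation}\label{J23}
J_2\lec\|n\|_Y\sum_{N'\le N}\Big(\frac{N'}N\Big)^{1/2}a_{N'},\qquad
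J_3\lec\|n\|_Y\sum_{N'\ge N}\Big(\frac N{N'}\Big)^{1/4}a_{N'} .
\end{equation}
Young's inequality gives \eqref{BE1}. For \eqref{BE3}, treat $NJ_1$ and $NJ_3$ in
the same way. In $NJ_2$ take the $\ell^2$ norm of $b_\la$, and use
$\sum_{N'}(N')^{1/2}a_{N'}\lec\|u\|_X^{1/2}\|u\|_{X^1}^{1/2}$.

By Proposition \ref{known} (ii) and Lemmas \ref{high} and \ref{low},
\begin{equation}\label{Wdy}
\begin{split}
\la^{-1/2}\|P_\la I_W(u,v)\|_{V^2_W}\lec{}&
\sum_{N\sim N'\gec\la}\Big(\frac\la N\Big)^{1/2}\log^{7/2}(2+N/\la)\,a_Na'_{N'}\\
&+\sum_{N\sim\la}\sum_{N'\le N}\Big(\frac{N'}N\Big)^{1/2}(a_Na'_{N'}+a_{N'}a'_N).
\end{split}
\end{equation}
This implies \eqref{BE2}. After multiplication by $\la^{1/2}$ it also gives
$\|I_W(u,u)\|_{\dot Y^0}\lec\|u\|_X\|u\|_{X^{1/2}}$, and \eqref{BE4} follows.
\end{proof}

\begin{cor}\label{short}
Fix $u\in X$ and $n\in Y$ on some interval. On $[0,T)$, the norms of
\[
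I_S(n,\cdot):X\to X,\qquad I_S(\cdot,u):Y\to X,\qquad
I_W(u,\cdot),\ I_W(\cdot,u):X\to Y
\]
tend to $0$ as $T\to0$.
\end{cor}

\begin{proof}
By Minkowski's inequality,
\begin{equation}\label{triv}
\|I_S(n,u)\|_X\lec T\|n\|_{L^\infty_{t,x}}\|u\|_X,\qquad
\|I_W(u,v)\|_Y\lec T\big\||\na|^{1/2}(u\bar v)\big\|_{L^\infty_tL^2_x}.
\end{equation}
The norms of $X$ and $Y$ are invariant under spatial translations, so the
$P_{\le M}$ are uniformly bounded on both spaces. Also $P_{>M}u\to0$ in $X$ and
$P_{>M}n\to0$ in $Y$ as $M\to\infty$. By Proposition \ref{BE}, we may thus assume
that the fixed argument has frequencies $\lec M$. Split the other argument at a
frequency $M'\gg M+N_0$. Its high part enters only $J_2$ or the second line of
\eqref{Wdy}, and contributes $O(((M+N_0)/M')^{1/2})$. By \eqref{triv} and
Bernstein's inequality, its low part contributes $O_{M'}(T)$.
\end{proof}

\section{Proof of the main theorem}

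A solution of \eqref{Z1} on $[0,T)$ means a solution of
\begin{equation}\label{IE}
u=S(t)u_0+I_S(n,u),\qquad n=W(t)n_0+I_W(u,u).
\end{equation}

\begin{prop}\label{wp}
There is $\delta>0$ such that (i)--(iv) hold for all $T<\infty$ and all data with
$\|(u_0,n_0)\|_{L^2\times\HH}\le\delta$. The constants in them do not depend on
$T$.

\noindent(i) (existence) There is a solution of \eqref{IE} with
$\|(u,n)\|_{X\times Y}\lec\|(u_0,n_0)\|_{L^2\times\HH}$.

\noindent(ii) (uniqueness) It is the only solution in $X\times Y$.

\noindent(iii) (dependence on the data) The map $(u_0,n_0)\mapsto(u,n)$ is
Lipschitz from this ball of $L^2\times\HH$ to $X\times Y$.

\noindent(iv) (persistence) If $(u_0,n_0)\in H^1\times L^2$, then
$\|u\|_{X^1}+\|n\|_{\dot Y^0}^2\lec\|u_0\|_{H^1}+\|n_0\|_2^2$.

\noindent(v) (large data) Every point of $L^2\times H^{-1/2}$ has a neighbourhood
and a time $T>0$ with the following property. For data in the neighbourhood,
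\eqref{IE} has exactly one solution with
$(u,n-W(t)P_{\le1}n_0)\in X\times\dot Y^{-1/2}$. This pair is a Lipschitz function
of the data.
\end{prop}

\begin{rem}\label{glob}
The system is invariant under $(u,n)(t)\mapsto(\bar u,\bar n)(-t)$. So (i) and (ii)
define a global solution in $C(\R;L^2\times\HH)$. In case (iv) it is also
continuous and bounded with values in $H^1\times L^2$.
\end{rem}

\begin{prop}[scattering]\label{scat}
For the solution in Remark \ref{glob} there are $(u_\pm,n_\pm)\in L^2\times\HH$
such that
\[
\|u(t)-S(t)u_\pm\|_2+\|n(t)-W(t)n_\pm\|_\HH\to0\qquad(t\to\pm\infty).
\]
If $(u_0,n_0)\in H^1\times L^2$, the convergence also holds in $H^1\times L^2$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{wp}]
For $z=(u,n)$ and $z'=(u',n')$ put $\mathcal B(z,z')=(I_S(n,u'),I_W(u,u'))$. Then
\eqref{IE} reads $z=z_0+\mathcal B(z,z)$, where $z_0$ is the free solution. By
\eqref{BE1} and \eqref{BE2}, $\mathcal B$ is a real bilinear map on $X\times Y$
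whose norm is bounded independently of $T$. The contraction principle on a ball
of radius $C\delta$ gives (i) and (iii).

If $z$ and $z'$ are two solutions with the same data, then
\[
z-z'=\mathcal B(z,z-z')+\mathcal B(z-z',z').
\]
By Corollary \ref{short}, they agree on a short interval. The argument can be
restarted at any time up to which they agree, because the norms behave well
under restriction and translation in time. This proves (ii).

For (iv), let $(u^{(j)},n^{(j)})$ be the Picard iterates. They are $O(\delta)$ in
$X\times Y$. Put $\alpha_j=\|u^{(j)}\|_{X^1}$ and $\beta_j=\|n^{(j)}\|_{\dot Y^0}$.
By \eqref{BE3} and \eqref{BE4},
\[
\alpha_{j+1}\lec\|u_0\|_{H^1}+\delta\alpha_j+\delta^{1/2}\beta_j\alpha_j^{1/2},
\qquad\beta_{j+1}^2\lec\|n_0\|_2^2+\delta^3\alpha_j .
\]
For small $\delta$ this gives
\[
\alpha_{j+1}+\beta_{j+1}^2\le C(\|u_0\|_{H^1}+\|n_0\|_2^2)
+\tfrac12(\alpha_j+\beta_j^2).
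\]
Each dyadic piece of the iterates converges, so Fatou's lemma yields (iv).

For (v), take $Y=\dot Y^{-1/2}$. Put $n^\flat=W(t)P_{\le1}n_0$ and
$z=(u,n-n^\flat)$. The equation becomes
\[
z=z_0+\mathcal Lz+\mathcal B(z,z),\qquad\mathcal Lz=(I_S(n^\flat,u),0),
\]
with $z_0=(S(t)u_0,W(t)P_{>1}n_0)\in X\times Y$. By \eqref{triv},
$\|\mathcal L\|\lec T\|n_0\|_{H^{-1/2}}$. Let $z_*$ be the value of $z_0$ at the
given point, and fix a small absolute $\rho>0$. By Corollary \ref{short}, the
norms of $\mathcal B(z_*,\cdot)$ and $\mathcal B(\cdot,z_*)$ tend to $0$ with $T$.
Hence, for small $T$ and for data within $c\rho$ of the given point, the
right-hand side is a contraction of the ball $\|z-z_*\|_{X\times Y}\le\rho$. Its
fixed point is Lipschitz in the data. Uniqueness follows as in (ii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{scat}]
The bounds in Proposition \ref{wp} do not depend on $T$. So $S(-t)u_N(t)$ and
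$W(-t)P_\la n(t)$ have finite $2$-variation on $[0,\infty)$, and they converge in
$L^2$ as $t\to\infty$. The same bounds give
\[
\sum_N\sup_{t\ge0}\|u_N(t)\|_2^2
+\sum_\la\mu(\la)^2\sup_{t\ge0}\|P_\la n(t)\|_2^2<\infty .
\]
By dominated convergence, $(S(-t)u(t),W(-t)n(t))$ converges in $L^2\times\HH$. For
data in $H^1\times L^2$, the same argument applies with Proposition \ref{wp} (iv).
The limit $t\to-\infty$ follows by time reversal.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} J.-G. Bak and A. Seeger, \emph{Extensions of the Stein--Tomas
theorem}, Math. Res. Lett. 18 (2011).

\bibitem{BBC} I. Bejenaru, V. Borges and T. Chan, \emph{Transference theory for
the trilinear restriction estimate and an application to the quadratic NLS in
3D}, arXiv:2610.22237.

\bibitem{BGHN} I. Bejenaru, Z. Guo, S. Herr and K. Nakanishi,
\emph{Well-posedness and scattering for the Zakharov system in four dimensions},
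Anal. PDE 8 (2015).

\bibitem{BH} I. Bejenaru and S. Herr, \emph{Convolutions of singular measures and
applications to the Zakharov system}, J. Funct. Anal. 261 (2011).

\bibitem{BHHT} I. Bejenaru, S. Herr, J. Holmer and D. Tataru, \emph{On the 2D
Zakharov system with $L^2$ Schr\"odinger data}, Nonlinearity 22 (2009).

\bibitem{BC} J. Bourgain and J. Colliander, \emph{On wellposedness of the
Zakharov system}, Int. Math. Res. Not. (1996).

\bibitem{CH} T. Candy and S. Herr, \emph{Transference of bilinear restriction
estimates to quadratic variation norms and the Dirac--Klein--Gordon system},
Anal. PDE 11 (2018).

\bibitem{CHN} T. Candy, S. Herr and K. Nakanishi, \emph{The Zakharov system in
dimension $d\ge4$}, J. Eur. Math. Soc. 25 (2023).

\bibitem{CN} T. Candy and K. Nakanishi, \emph{Scattering for the 4D Zakharov
system below the ground state}, arXiv:2606.19634.

\bibitem{Fo} D. Foschi, \emph{Maximizers for the Strichartz inequality}, J. Eur.
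Math. Soc. 9 (2007).

\bibitem{GTV} J. Ginibre, Y. Tsutsumi and G. Velo, \emph{On the Cauchy problem
for the Zakharov system}, J. Funct. Anal. 151 (1997).

\bibitem{GLNW} Z. Guo, S. Lee, K. Nakanishi and C. Wang, \emph{Generalized
Strichartz estimates and scattering for 3D Zakharov system}, Comm. Math. Phys.
331 (2014).

\bibitem{GN} Z. Guo and K. Nakanishi, \emph{Small energy scattering for the
Zakharov system with radial symmetry}, Int. Math. Res. Not. (2014).

\bibitem{GN2} Z. Guo and K. Nakanishi, \emph{Global dynamics above the ground
state energy for the 3D Zakharov system}, arXiv:2608.14993.

\bibitem{HHK} M. Hadac, S. Herr and H. Koch, \emph{Well-posedness and scattering
for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non
Lin\'eaire 26 (2009); erratum, 27 (2010).

\bibitem{HPS} Z. Hani, F. Pusateri and J. Shatah, \emph{Scattering for the
Zakharov system in 3 dimensions}, Comm. Math. Phys. 322 (2013).

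\bibitem{Ho} J. Holmer, \emph{Local ill-posedness of the 1D Zakharov system},
Electron. J. Differential Equations (2007), no. 24.

\bibitem{KK} I. Kato and S. Kinoshita, \emph{Global well-posedness and scattering
for the Zakharov system at the critical space in three spatial dimensions with
small and radial initial data}, J. Math. Anal. Appl. (2023).

\bibitem{KTs} I. Kato and K. Tsugawa, \emph{Scattering and well-posedness for the
Zakharov system at a critical space in four and more spatial dimensions},
Differential Integral Equations 30 (2017); arXiv:1512.00551.

\bibitem{Ka} T. Kato, \emph{Wave operators and similarity for some
non-selfadjoint operators}, Math. Ann. 162 (1966).

\bibitem{KeT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J.
Math. 120 (1998).

\bibitem{KoT} H. Koch and D. Tataru, \emph{Dispersive estimates for principally
normal pseudodifferential operators}, Comm. Pure Appl. Math. 58 (2005).

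\bibitem{JL} J. Lee, \emph{An endpoint estimate of the bilinear paraboloid
restriction operator}, arXiv:2106.15619.

\bibitem{SL} S. Lee, \emph{Bilinear restriction estimates for surfaces with
curvatures of different signs}, Trans. Amer. Math. Soc. 358 (2006).

\bibitem{Sa} A. Sanwal, \emph{Local well-posedness for the Zakharov system in
dimension $d\le3$}, arXiv:2103.09259.

\bibitem{St} E. M. Stein, \emph{Harmonic Analysis}, Princeton University Press,
1993.

\bibitem{Ta} T. Tao, \emph{A sharp bilinear restriction estimate for
paraboloids}, Geom. Funct. Anal. 13 (2003).

\bibitem{Y} J. U. Yang, \emph{An endline bilinear restriction estimate for
paraboloids}, arXiv:2202.13905.

\end{thebibliography}

\end{document}
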